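# Pro-$p$ Tarski monsters and the Hausdorff spectrum problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ we construct a 2-generated torsion-free pro-$p$ group that is not $p$-adic analytic and in which every closed subgroup is open or procyclic. Its Hausdorff spectrum is $\{0,1\}$ with respect to each of the five standard filtration series. Thus finiteness of the Hausdorff spectrum does not characterise $p$-adic analytic groups, which answers a question going back to Barnea and Shalev. The group also gives a negative answer to the question of Lubotzky and Mann whether every Noetherian pro-$p$ group is $p$-adic analytic.

## 1. Introduction

Let $G$ be an infinite finitely generated pro-$p$ group with a filtration series $\mathcal S=(G_i)$ of open normal subgroups. The Hausdorff dimension of a closed subgroup $H$ is
$$\operatorname{hdim}^{\mathcal S}_G(H)=\liminf_{i\to\infty}\frac{\log|HG_i:G_i|}{\log|G:G_i|},$$
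and $\operatorname{hspec}^{\mathcal S}(G)$ is the set of these numbers. There are five standard series:

- the $p$-power series $\mathcal P$;
- the iterated $p$-power series $\mathcal P^*$;
- the Frattini series $\mathcal F$;
- the dimension subgroup series $\mathcal D=(D_i(G))$;
- the lower $p$-series $\mathcal L=(P_i(G))$.

**Previous results.** Barnea and Shalev [2] proved that $p$-adic analytic groups have finite spectrum for $\mathcal P$. This was extended to the other series in [9] and [7]. The main open problem has been the converse: *does a finite spectrum force $G$ to be $p$-adic analytic?* See [2, Problem 1] and [9, Problem 1.4(3)].

Klopsch, Thillaisundaram and Zugadi-Reizabal [9] proved the converse for soluble groups and $\mathcal S\in\{\mathcal P,\mathcal F,\mathcal D\}$. Non-abelian direct products of finitely many free pro-$p$ groups have full spectrum for $\mathcal F$ and $\mathcal D$ [6] and for $\mathcal L$ [8]. The problem is recorded as open for all five series in [8].

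An older question, due to Lubotzky and Mann [10], asks whether a *Noetherian* pro-$p$ group, one whose closed subgroups are all finitely generated, must be $p$-adic analytic. The closest construction we know is that of Ershov and Jaikin-Zapirain [5]. They found infinite finitely generated residually-$p$ torsion groups in which every finitely generated subgroup is finite or of finite index. That result concerns abstract groups and does not control the uncountably many closed subgroups of a pro-$p$ completion.

**New results.** We answer both questions negatively.

**Theorem A.** *Let $p$ be a prime and $d\ge2$. Every $d$-generated finite $p$-group is a quotient of a $d$-generated pro-$p$ group $G$ with the following properties.*

1. *$G$ is torsion-free, and every closed subgroup of $G$ is open or procyclic.*
2. *$\limsup_{i}\frac1i\log_p|G:P_i(G)|=\infty$. In particular, $G$ has infinite rank and is not $p$-adic analytic.*

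**Corollary B.** *For these groups, $\operatorname{hspec}^{\mathcal S}(G)=\{0,1\}$ for every $\mathcal S\in\{\mathcal P,\mathcal P^*,\mathcal F,\mathcal D,\mathcal L\}$.*

**Corollary C.** *These groups are Noetherian and hereditarily just infinite.*

The preprint [1] announces that a countably based pro-$p$ group is analytic whenever its non-open closed subgroups have finite rank. Theorem A contradicts that announcement. We have not analysed the argument given there. Our proof of Theorem A is self-contained apart from textbook facts on finite $p$-groups and pro-$p$ groups.

**Outline.** The group $G$ is an inverse limit of finite $p$-groups. Each is a quotient of an auxiliary infinite group that acts on a finite set with sections in the pro-$p$ wreath product $\mathbb Z_p\wr\mathbb Z_p$. We call a subgroup *ample* if it contains enough of the base groups of these wreath products.

A *surgery* (§5) replaces everything below a finite quotient by a new kernel. This kernel is ample, and it is contained in every subgroup lying over an ample one. So an ample subgroup contains all later kernels and is open in the limit.

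The key point (§4) is that an almost arbitrary group $T$ can be built into a surgery. With $T$ chosen as in §3, three surgeries make ample all subgroups that are non-cyclic in a given finite quotient (§6).

We use three known devices: the Kaloujnine–Krasner embedding, commutators of functions whose supports meet in one point [11], and iterated commutators to isolate a coordinate in a subdirect product (compare [3]).

## 2. Preliminaries

Subgroups are closed, homomorphisms are continuous, and generation is topological. Groups act on the right. We write $H'=[H,H]$ and put $C=\mathbb Z/p^2$.

### Wreath products

For a group $B$ and a non-empty finite set $\Omega$, put $B\wr\Omega=B^\Omega\rtimes\operatorname{Sym}(\Omega)$. An element $g$ consists of a permutation of $\Omega$ and *sections* $g|_\omega\in B$, with
$$(gh)|_\omega=g|_\omega\,h|_{\omega g}.$$
We regard $(B\wr Y)\wr\Omega$ as a subgroup of $B\wr(\Omega\times Y)$.

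Suppose $H$ is given with a homomorphism to $B\wr\Omega$, and let $\Sigma\subseteq\Omega$. We write $H_{(\Sigma)}$ for the pointwise stabiliser of $\Sigma$. We write $H[\Sigma]\le B^\Sigma$ for its image under $h\mapsto(h|_\omega)_{\omega\in\Sigma}$. For a single point we write $H_\omega$ and $H[\omega]$.

The *odometer* $O_b\le C\wr(\mathbb Z/p^b)$ is generated by the element that adds $1$, has section $1\in C$ at the point $-1$, and has section $0$ elsewhere. It is cyclic of order $p^{b+2}$. Each point stabiliser equals $\{g:g^{p^2}=1\}$, and the section at that point maps it isomorphically onto $C$.

For a finite $p$-group $F$ we regard $F\times O_b^n$ as a subgroup of $(F\times C^n)\wr(\mathbb Z/p^b)^n$, with $F$ embedded as constant functions.

**Lemma 2.1.**

(a) *Let $H$ be a finite $p$-group, and let $H_0\le H$ contain all solutions of $g^{p^2}=1$. If $H$ is non-trivial (respectively, non-cyclic), then so is $H_0$.*

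(b) *If $H\le F\times O_b^n$ is non-trivial (respectively, non-cyclic), then so is $H[z]\le F\times C^n$ for every point $z$.*

*Proof.* A non-trivial finite $p$-group has an element of order $p$. A non-cyclic one contains $(\mathbb Z/p)^2$ or the quaternion group of order $8$. This gives (a). Part (b) follows because $H_z$ contains all solutions of $g^{p^2}=1$ and $H_z\cong H[z]$. ∎

### Ample subgroups

Put
$$M=\mathbb Z_p[[t]],\qquad s=1+t,\qquad L=M\rtimes\langle s\rangle,$$
where $\langle s\rangle\cong\mathbb Z_p$ acts on $M$ by multiplication. Let $\chi:L\to\mathbb Z_p$ have kernel $M$ and send $s$ to $1$. Then $L'=tM$, $L/L'\cong\mathbb Z_p^2$ and $L/\Phi(L)\cong\mathbb F_p^2$. For $u\in M$ and $h\in L$ we have $[u,h]=u(s^{\chi(h)}-1)$.

For $a\ge1$ put
$$f_a=(s^{p^a}-1)^a.$$
This is a monic polynomial in $s$ with constant term $\pm1$.

For the rest of this section, $\Gamma$ is a pro-$p$ group with a homomorphism to $L\wr\Omega$. Let $H\le\Gamma$ and $\Sigma\subseteq\Omega$.

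- The *rank of $H$ on $\Sigma$* is the $\mathbb Z_p$-rank of $\chi(H[\Sigma])\le\mathbb Z_p^\Sigma$. It does not change on passing to an open subgroup of $H$.
- $H$ is *$a$-ample on $\Sigma$* if $H[\Sigma]\supseteq(f_aM)^\Sigma$ and, for each $\omega\in\Sigma$, some $h\in H_{(\Sigma)}$ has $\chi(h|_\omega)=p^a$.

"Ample" means $a$-ample for some $a$. Being $a$-ample is preserved on increasing $a$, enlarging $H$, or shrinking $\Sigma$.

**Lemma 2.2.** *Given $a$ and an open normal subgroup $N$ of $\Gamma$, there is $a^*$ such that $H\cap N$ is $a^*$-ample on $\Sigma$ whenever $H$ is $a$-ample on $\Sigma$.*

*Proof.* Let $|\Gamma:N|=p^c$ and $\omega\in\Sigma$. Choose $h\in H_{(\Sigma)}$ with $\chi(h|_\omega)=p^a$. Then $h^{p^c}\in N$.

Let $u\in H_{(\Sigma)}$ have image in $L^\Sigma$ supported at $\omega$, with value $v\in f_aM$. Then $[u,h^{p^c}]\in H\cap N$ has image supported at $\omega$, with value $v(s^{p^{a+c}}-1)$. So $a^*=a+c+1$ works. ∎

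A *standard family* in $\Gamma$ is the set of all subgroups having non-cyclic image in one fixed finite quotient of $\Gamma$.

**Lemma 2.3.** *Suppose all members of a standard family have rank at least $r$ on $\Sigma$. Then there is $j$ such that, for every member $H$, the projection of $\chi(H[\Omega])$ to $\mathbb Z_p^\Sigma$ contains $p^j\Lambda$ for some direct summand $\Lambda$ of rank $r$.*

*Proof.* The pairs $(g,h)$ that generate a member of the family form a compact set, and every member contains such a pair.

For each pair there are $r$ abstract words in $g,h$ that lie in $\Gamma_{(\Omega)}$ and whose vectors in $\mathbb Z_p^\Sigma$ have a non-zero $r\times r$ minor. For all nearby pairs, the same words lie in $\Gamma_{(\Omega)}$ and the minor has the same valuation. By compactness the valuations can be bounded by a single $j$. The elementary divisor theorem finishes the proof. ∎

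**Lemma 2.4.** *Suppose all members of a standard family are $a$-ample on every point of $\Omega$ and have rank $2$ on every pair of distinct points. Then there is $a^*$ such that all members are $a^*$-ample on $\Omega$.*

*Proof.* By Lemmas 2.2 and 2.3 we may increase $a$, uniformly in $H$, so that the following hold for each $\omega$.

- $H_{(\Omega)}$ is $a$-ample on $\omega$.
- For each $\eta\ne\omega$, some $h_\eta\in H[\Omega]$ has $\chi$-value $p^a$ at $\omega$ and $0$ at $\eta$.

Let $v\in f_aM$. Choose $u,h\in H[\Omega]$ such that $u$ has value $v$ at $\omega$ and $h$ has $\chi$-value $p^a$ there. Then $[u,h]\in M^\Omega$. Taking successive commutators with all the $h_\eta$ gives an element supported at $\omega$, with value $v(s^{p^a}-1)^{|\Omega|}$. So $a^*=a+|\Omega|$ works. ∎

**Lemma 2.5.** *If $\Gamma$ is ample on $\Omega$, then for every $k$ it has a finite quotient $Q$ with $\log_p|Q:P_i(Q)|\ge ki$ for some $i\ge1$.*

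*Proof.* Let $\mathfrak m=(p,t)$ and $L_n=\mathfrak m^n\rtimes\langle s^{p^n}\rangle$. Since $s^{p^n}-1\in\mathfrak m^{n+1}$, these subgroups form a central series of $L$ with elementary abelian factors.

Let $\Gamma(n)$ be the preimage of $L_n^\Omega$ in $\Gamma$, and put $c=|\Gamma:\Gamma(0)|$. Each $\Gamma(n)/\Gamma(n+1)$ is a module over $\mathbb F_p[\Gamma/\Gamma(0)]$, whose augmentation ideal has zero $c$-th power. Hence $P_{c(n+1)}(\Gamma)\le\Gamma(n)$. If $\Gamma$ is $a$-ample, then
$$\log_p|\Gamma:\Gamma(n)|\ \ge\ \log_p|(f_aM+\mathfrak m^n):\mathfrak m^n|\ \ge\ \tfrac12n(n+1)-n\deg f_a .$$
Take $Q=\Gamma/\Gamma(n)$ with $n$ large. ∎

## 3. A group that detects non-cyclic subgroups

**Proposition 3.1.** *Let $R$ be a finite $p$-group, $R_1\trianglelefteq R$ and $m\ge1$. There exist*

- *a pro-$p$ group $T$ with an epimorphism $T\to R$, $g\mapsto\bar g$, whose kernel we denote by $T_0$,*
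- *a homomorphism $T\to L\wr\Xi$, and*
- *a map $\Xi\to R$, $\xi\mapsto\bar\xi$, with $\overline{\xi g}=\bar\xi\bar g$,*

*such that the following hold.*

**(T1)** *$T_0'$ is open in $T$. It is ample on $\Xi$, has rank at least $|\Xi|/2$ on $\Xi$, and has rank $2$ on every pair of distinct points.*

**(T2)** *If $g^{p^2}=1$, then $g$ acts trivially on $\Xi$. If $\bar g\ne1$, then all orbits of $g$ on $\Xi$ have length at least $m$.*

**(T3)** *If $R_1=1$ and $H\le T$ has non-cyclic image in $R$, then $H[\xi]=L$ for all $\xi\in\Xi$.*

**(T4)** *Let $\xi_1,\xi_2\in\Xi$, and let $g_1,h_1,g_2,h_2\in T$ map into $R_1$. Suppose that the four elements*
$$\bar\xi_i\,\bar g_i\,\bar\xi_i^{-1},\qquad \bar\xi_i\,\bar h_i\,\bar\xi_i^{-1}\qquad(i=1,2)$$
*are linearly independent modulo $\Phi(R_1)$. Then there are words $w_j$ such that $w_j(g_i,h_i)$ fixes $\xi_i$ and the pairs $\big(w_j(g_1,h_1)|_{\xi_1},\,w_j(g_2,h_2)|_{\xi_2}\big)$ generate $L\times L$.*

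*Proof.* Choose a non-abelian free pro-$p$ group $E$ of finite rank mapping onto $R$. Let $E_0\le E_1$ be the preimages of $1$ and $R_1$, and put $V=E_1/\Phi(E_1)$.

**A generic functional.** For $e\ge2$ and $0\le j\le e-2$, consider the left-normed commutator of length $e$
$$w_j(x,y)=[x,\underbrace{y,\dots,y}_{j+1},\underbrace{x,\dots,x}_{e-2-j}].$$
As a Lie polynomial in the free associative algebra it is non-zero, since the monomial $y^{j+1}x^{e-1-j}$ has coefficient $\pm1$. Different $j$ give different bidegrees.

So for independent $u,v\in V$, the $e-1$ tensors $w_j(u,v)\in V^{\otimes e}$ are independent. For independent $u_1,v_1,u_2,v_2$, all $2(e-1)$ tensors $w_j(u_i,v_i)$ are independent.

For all large $e$ there is a linear map $\lambda:V^{\otimes e}\to\mathbb F_p^2$ such that:

(i) for all independent $u,v$, the vectors $\lambda w_j(u,v)$ span $\mathbb F_p^2$;

(ii) for all independent $u_1,v_1,u_2,v_2$, the vectors $(\lambda w_j(u_1,v_1),\lambda w_j(u_2,v_2))$ span $\mathbb F_p^4$.

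Indeed, a uniformly random $\lambda$ fails for a given tuple with probability at most $p^{4-(e-1)}$, and there are at most $|V|^2+|V|^4$ tuples.

Put $E_2=D_e(E_1)$, the $e$-th dimension subgroup of $E_1$. It is open and normal in $E$, and these subgroups tend to $1$ as $e\to\infty$. Since $E$ is torsion-free and $E\setminus E_0$ is compact, we may fix $e$ so large that $\lambda$ exists and:

- $E_2\le E_0$, and $B=E_0/E_2$ is non-cyclic;
- every element of $E\setminus E_0$ has order at least $m$ modulo $E_2$.

The degree-$e$ term of the Magnus expansion is a homomorphism $E_2\to V^{\otimes e}$. It is invariant under conjugation by $E_1$, and it sends group commutators of length $e$ to the corresponding Lie commutators. Composing with it, we regard $\lambda$ as a homomorphism
$$\lambda:E_2\to\mathbb F_p^2=L/\Phi(L).$$
This homomorphism is onto by (i).

**Definition of $T$.** Let $\Xi=E/E_2$, with its natural map to $R$. The fibres of this map have $|B|\ge4$ points. Choose transversals $\{b\}$ for $E_2$ in $E_0$ and $\{r\}$ for $E_0$ in $E$, and use the products $br$ as representatives $r_\xi$ of the points of $\Xi$. Define a homomorphism $\iota:E\to\mathbb F_p^2\wr\Xi$ by right translation on $\Xi$ and
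$$\iota(g)|_\xi=\lambda\big(r_\xi\,g\,r_{\xi g}^{-1}\big).$$

The sections of $\iota(g)$ sum to zero over each fibre. To see this for the fibre of $r$, write $rg=g_0r_1$ with $g_0\in E_0$ and $r_1$ in the transversal. Let $n$ be the order of $g_0$ in $B$. Summing along the cycles of $g_0$ on $B$, and using the invariance of $\lambda$, gives $(|B|/n)\,\lambda(g_0^n)$. This is zero because $B$ is non-cyclic.

The map $\iota$ factors through the finite group $\bar E=E/E_2'E_2^{p^2}$. Let $T$ consist of the pairs $(g,x)\in\bar E\times(L\wr\Xi)$ such that

- $x$ reduces to $\iota(g)$ modulo $\Phi(L)$, and
- the sections of $x$ sum to zero in $L/L'$ over each fibre.

Then $T$ is a pro-$p$ group mapping onto $\bar E$, and hence onto $R$. The kernel of $T\to\bar E$ is
$$T_2=\{x\in\Phi(L)^\Xi:\ x\text{ sums to zero in }L/L'\text{ over each fibre}\}\ \supseteq\ (tM)^\Xi .$$

**(T1).** The group $T_0$ acts on each fibre through the regular action of $B$. On each fibre, $T_2/(tM)^\Xi$ contributes two copies of the augmentation ideal of $\mathbb Z_p[B]$. So $T_2/(tM)^\Xi$ has finite $T_0$-coinvariants.

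Since $\lambda$ is onto, $T_0[\xi]=L$ for all $\xi$. Hence $[T_2,T_0]\supseteq(t^2M)^\Xi$.

As fibres have at least three points, $T_2$ contains two elements whose supports meet only at a given $\xi$, with values $p\in M$ and $s^p$ there. Their commutator is supported at $\xi$, with value $p(s^p-1)\equiv p^2t \pmod{t^2M}$.

It follows that $T_2/[T_2,T_0]$ is finite, so $T_0'$ is open in $T$.

The group $T_2$ is $1$-ample on $\Xi$, and $\chi(T_2)$ consists of the vectors in $(p\mathbb Z_p)^\Xi$ with zero sum on each fibre. So $T_2$ has the stated ampleness and ranks. They pass to its open subgroup $T_2\cap T_0'$, using Lemma 2.2, and therefore to $T_0'$.

**(T2).** Let $g\in E$ have order $p^j>1$ modulo $E_2$. The group $\langle g\rangle E_2$ is free, so its map onto $\mathbb Z/p^j$ lifts to a map to $\mathbb Z_p$. The lift sends $g$ to a unit and sends $E_2'E_2^{p^2}$ into $p^{j+2}\mathbb Z_p$. Thus $g^{p^2}\ne1$ in $\bar E$, which proves the first assertion. The second holds by the choice of $e$.

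**(T4).** For $g,h\in E_1$, the element $w_j(g,h)$ lies in $E_2$, so it fixes $\Xi$ pointwise. Moreover,
$$\iota(w_j(g,h))|_\xi=\lambda\,w_j\big(r_\xi gr_\xi^{-1},\ r_\xi hr_\xi^{-1}\big),\tag{3.1}$$
where the arguments on the right are read in $V$. Elements of $E_1$ that are independent in $R_1/\Phi(R_1)$ are independent in $V$. By (ii), the pairs in (T4) generate $L\times L$ modulo its Frattini subgroup, so they generate $L\times L$.

**(T3).** Here $E_1=E_0$. Choose two elements of $H$ that generate a non-cyclic subgroup of $R$. Lift their images in $\bar E$ to $g,h\in E$, and put $J=\langle g,h\rangle$.

The free group $JE_0$ has a basis consisting of $g$, $h$ and elements of $E_0$. Killing the latter elements gives a retraction onto $J$ that is compatible with the map to $R$. So $J\cap E_0$ is a retract of $E_0$. It is open in the free group $J$ of rank $2$, so it is free of rank at least $2$.

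Hence $J\cap E_0$ contains two elements that are independent in $V$. Their conjugates by $r_\xi$ are also independent. By (3.1) and (i), $H[\xi]$ maps onto $L/\Phi(L)$, and so $H[\xi]=L$. ∎

## 4. Splitting off the finite quotient

The group $T$ is a highly non-split extension of $R$. We now place it inside a wreath product in such a way that the finite quotient becomes a direct factor, modulo the commutator subgroup of the kernel.

**Proposition 4.1.** *Let $F$ be a finite $p$-group and $R=F\times C^3$. Let $T\to R$ be an epimorphism of pro-$p$ groups whose kernel $T_0$ has finite abelianisation. Then there exist $b$ and a pro-$p$ subgroup $S\le T\wr Z$, where $Z=(\mathbb Z/p^b)^3$, such that the image of $S$ in $R\wr Z$ is $F\times O_b^3$ and $S_0=\ker(S\to F)$ satisfies the following.*

(a) *$S_0'\supseteq(T_0')^Z$. In particular, $A=S_0/S_0'$ is finite.*

(b) *$S/S_0'=A\times F$, and the projection to $F$ is induced by the given map $S\to F$.*

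*Proof.* Choose $w,\ell\ge1$ such that $T_0/T_0'$ is annihilated by $p^w$ and by the $\ell$-th power of the augmentation ideal of $F$. Put $b=\ell+w$.

Let $T_F\le T$ be the preimage of $F\times1$, embedded in $T^Z$ as constant functions. Let $\tau_1,\tau_2,\tau_3\in T$ lift the standard generators of $C^3$. Let $\sigma_i\in T\wr Z$ add $1$ to the coordinate $z_i$, with section $\tau_i$ where $z_i=-1$ and trivial section elsewhere. The images of $T_F$ and the $\sigma_i$ in $R\wr Z$ generate $F\times O_b^3$.

The group $W=(T_0/T_0')^Z$ is a module over $\mathbb Z_p[F\times O_b^3]$. Let $J$ and $I$ be the ideals generated by the augmentation ideals of $F$ and of $O_b^3$, respectively. They commute, and $WJ^\ell=0$. Put
$$W_1=W(I+J)^{\ell-1},\qquad W_2=W(I+J)^{\ell}.$$
Since $WJ^\ell=0$, we have
$$W_2=W_1I.\tag{4.1}$$
Let $\widehat W_i$ be the preimage of $W_i$ in $T_0^Z$, and define
$$S=\langle\,\widehat W_1,\ T_F,\ \sigma_1,\sigma_2,\sigma_3\,\rangle.$$

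Consider the following elements of $T_0^Z$:

- the constant functions;
- the commutators $[g,\sigma_i]$ with $g\in T_F$;
- the commutators $[\sigma_i,\sigma_j]$;
- the powers $\sigma_i^{p^{b+2}}$.

We claim that they all lie in $\widehat W_2$. Each involves at most two of the $\sigma_i$. It therefore commutes with translation in a remaining direction $k$, so as a function it is independent of $z_k$. This is the reason for using three odometers.

Let $v\in W$ be independent of $z_k$, and let $v_0$ be its restriction to the plane $z_k=0$, extended by zero. The sections of $\sigma_k$ are trivial for $0\le z_k\le p^b-2$. Hence
$$v=v_0\sum_{n=0}^{p^b-1}\sigma_k^n=v_0\prod_{i=0}^{b-1}\big(1+\sigma_k^{p^i}+\dots+\sigma_k^{(p-1)p^i}\big).$$
Each factor of the product lies in $(p)+I$. Thus
$$v\in W((p)+I)^b\subseteq WI^\ell\subseteq W_2,$$
which proves the claim.

By the claim, the subgroup of $S/\widehat W_2$ generated by $T_F$ and the $\sigma_i$ satisfies the defining relations of $F\times O_b^3$. It therefore maps isomorphically onto $F\times O_b^3$. Also $W_1/W_2$ is central in $S/\widehat W_2$. So
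$$S/\widehat W_2=(W_1/W_2)\times O_b^3\times F.$$
In particular, $S_0=\langle\widehat W_1,\sigma_1,\sigma_2,\sigma_3\rangle$ and $S_0'\le\widehat W_2$. It remains to prove that $S_0'=\widehat W_2$.

Let $v\in W$ be supported at the origin. Then $v(1-\sigma_i)^{\ell-1}\in W_1$ is supported on the $i$-th axis. It has the same value at the origin as $v$, because $\ell\le p^b$.

So for any $x,y\in T_0$, the group $\widehat W_1$ contains a function supported on the first axis with value $x$ at the origin. It also contains a function supported on the second axis with value $y$ at the origin. Their commutator is supported at the origin, with value $[x,y]$. Conjugating by the $\sigma_i$ gives $(T_0')^Z\le S_0'$.

Finally, the commutators $[\widehat W_1,\sigma_i]$ generate $W_1I$ modulo $(T_0')^Z$. By (4.1), $S_0'=\widehat W_2$. ∎

## 5. Surgery

A *model* $(\Gamma,\Omega)$ is a pro-$p$ group $\Gamma$ with a homomorphism to $L\wr\Omega$ such that every solution of $g^{p^2}=1$ in $\Gamma$ acts trivially on $\Omega$. Restricting to a non-empty invariant subset of $\Omega$ gives another model.

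An open normal subgroup $N$ is *admissible* if it acts trivially on $\Omega$ and every solution of $g^{p^2}=1$ in $\Gamma/N$ acts trivially on $\Omega$. By compactness, all sufficiently small open normal subgroups of a model are admissible.

**Proposition 5.1.** *Let $(\Gamma,\Omega)$ be a model, $N$ an admissible subgroup, and $a,m\ge1$. Put $Q=\Gamma/N$ and $R=Q\times C^4$. Choose $R_1\trianglelefteq R$, and let $T,\Xi$ be given by Proposition 3.1.*

*Then there exist a finite set $X=\Omega\times X_0$, a pro-$p$ group $\widetilde\Gamma\le T\wr X$, and epimorphisms onto a finite $p$-group*
$$\Gamma\xrightarrow{\ \psi\ }\bar\Gamma\xleftarrow{\ \pi\ }\widetilde\Gamma$$
*with $\ker\psi\le N$. In particular, $\widetilde\Gamma$ maps onto $Q$. Put*
$$\Theta=X_0\times\Xi,\qquad\widetilde\Omega=X\times\Xi=\Omega\times\Theta,\qquad K=\ker\pi .$$
*For $H\le\widetilde\Gamma$ put $H^\downarrow=\psi^{-1}(\pi(H))\le\Gamma$. The following hold.*

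**(S1)** *$(\widetilde\Gamma,\widetilde\Omega)$ is a model. The projection $\widetilde\Omega\to\Omega$ is equivariant, where $\widetilde\Gamma$ acts on $\Omega$ through $Q$.*

**(S2)** *$K$ is ample on $\widetilde\Omega$. It has rank $2$ on every pair of distinct points, and rank at least $|\Theta|/2$ on each block $\{\omega\}\times\Theta$.*

**(S3)** *If $H^\downarrow$ is $a$-ample on $\Sigma\subseteq\Omega$, then $H[\Sigma\times\Theta]\supseteq K[\Sigma\times\Theta]$. If $H^\downarrow$ is $a$-ample on $\Omega$, then $H\supseteq K$.*

**(S4)** *If $g\in\widetilde\Gamma$ has non-trivial image in $Q$, then all its orbits on $\widetilde\Omega$ have length at least $m$.*

**(S5)** *If $R_1=1$ and $H$ has non-cyclic image in $Q$, then $H[\eta]=L$ for all $\eta\in\widetilde\Omega$.*

**(S6)** *Let $x\in X$. For $g\in\widetilde\Gamma$, the section $g|_x\in T$ has the same image in $Q$ as $g$. If $H$ acts trivially on $\Omega$, then the image of $H_x$ in any elementary abelian quotient of $H$ has codimension at most $4$.*

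*Proof.* Apply Proposition 4.1 with $F=Q\times C$. This gives $S\le T\wr Z$ with
$$S/S_0'=A\times Q\times C.$$
Let $a^*$ be given by Lemma 2.2 for $a$ and $N$. Put $f=f_{a^*}$ and $n=\deg f$.

**A homomorphism from $L$.** Choose generators $\alpha_1,\dots,\alpha_r$ of $A$, and put $y_i=(2n+1)2^i$. The differences $y_l-y_i$ with $l\ne i$ are pairwise distinct non-zero multiples of $2n+1$.

Let $Y=\mathbb Z/p^c$, where $p^c>2(y_r+n)$. Define $\varphi\in A^Y$ by $\varphi(y_i)=\alpha_i$ and $\varphi=0$ elsewhere. Make $A^Y$ an $M$-module by letting $s$ shift supports by $+1$. There is a homomorphism
$$L\to(A\times C)\wr Y\tag{5.1}$$
that sends $s$ to the generator of $O_c$ and sends $v\in M$ to $\varphi v\in A^Y$.

Let $\Delta\le S_0^Y$ be the full preimage of the submodule $\varphi fM\le A^Y$. We claim that
$$\Delta'=(S_0')^Y.\tag{5.2}$$
Let $i\ne j$, and consider two elements of $\varphi fM$.

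- The function $\varphi fs^{-y_i}$ is supported in $\bigcup_l(y_l-y_i+[0,n])$ and has value $\pm\alpha_i$ at $0$.
- The function $\varphi fs^{-y_j-n}$ is supported in $\bigcup_l(y_l-y_j+[-n,0])$ and has value $\alpha_j$ at $0$.

These two sets meet only at $0$. Fix lifts $\hat\alpha_i\in S_0$ of the $\alpha_i$; they generate $S_0$. Change the sign of the first function if necessary. Then lift both functions to $\Delta$ without enlarging their supports, with values $\hat\alpha_i$ and $\hat\alpha_j$ at $0$. The commutator of the lifts is supported at $0$, with value $[\hat\alpha_i,\hat\alpha_j]$.

Since $\Delta$ projects onto $S_0$ at the coordinate $0$, the group $\Delta'$ contains the copy of $S_0'$ at that coordinate. As $\Delta$ is invariant under shifts, (5.2) follows.

**Definition of $\widetilde\Gamma$.** Apply (5.1) to all sections of $\Gamma\to L\wr\Omega$. Then attach to every resulting section of $g$ the extra coordinate $gN\in Q$. This defines a homomorphism
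$$\psi:\Gamma\to(A\times Q\times C)\wr(\Omega\times Y)=(S/S_0')\wr(\Omega\times Y)$$
with $\ker\psi\le N$. Let $\bar\Gamma$ be its image. Let $\widetilde\Gamma$ be the full preimage of $\bar\Gamma$ in $S\wr(\Omega\times Y)$, and let $\pi$ be the projection. With $X_0=Y\times Z$ we have $\widetilde\Gamma\le T\wr X$ and
$$K=(S_0')^{\Omega\times Y}\supseteq(T_0')^X .$$

**(S2).** This follows from the last inclusion and (T1).

**(S3).** By the choice of $f$, we have $(H^\downarrow\cap N)[\Sigma]\supseteq(fM)^\Sigma$. Elements of $N$ have trivial $Q$-coordinate. So the image of $H[\Sigma\times Y]\le S^{\Sigma\times Y}$ modulo $(S_0')^{\Sigma\times Y}$ contains $(\varphi fM)^\Sigma$.

Thus $H[\Sigma\times Y]\cap\Delta^\Sigma$ supplements $(S_0')^{\Sigma\times Y}$ in $\Delta^\Sigma$. By (5.2), $(S_0')^{\Sigma\times Y}$ lies in the Frattini subgroup of $\Delta^\Sigma$. Hence
$$H[\Sigma\times Y]\supseteq\Delta^\Sigma\supseteq(S_0')^{\Sigma\times Y}.$$
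Both assertions follow.

**The layers of the action.** Let $x=(\omega,y,z)\in X$. The construction has three layers.

1. $\widetilde\Gamma$ acts on $\Omega$ through $Q$.
2. $\widetilde\Gamma_\omega$ acts on $\{\omega\}\times Y$ with sections in $S$. After reducing the sections to $Q\times C$, its image lies in $Q\times O_c$.
3. $\widetilde\Gamma_{(\omega,y)}$ acts on $\{(\omega,y)\}\times Z$ with sections in $T$. After reducing the sections to $R$, its image lies in $(Q\times C)\times O_b^3$.

In every layer, the $Q$-coordinate is the image of the given element in $Q$.

**(S6).** The first assertion has just been noted. In layers 2 and 3 the action is by translations of $Y$ and $Z$. So the successive stabilisers are normal in their predecessors, with quotients generated by at most $1$ and $3$ elements. This gives the second assertion.

**(S1).** Equivariance is layer 1. Suppose $g^{p^2}=1$. Then $g$ fixes $\Omega$ pointwise by admissibility. By the description of point stabilisers in odometers, it fixes $\Omega\times Y$ and then $X$ pointwise. Its sections in $T$ now have order dividing $p^2$, so by (T2) it fixes $\widetilde\Omega$ pointwise.

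**(S4) and (S5).** Let $H$ have non-trivial (respectively, non-cyclic) image in $Q$. Apply Lemma 2.1(a) in layer 1, using admissibility, and Lemma 2.1(b) in layers 2 and 3. We find that $H[x]\le T$ has non-trivial (respectively, non-cyclic) image in $R$, for every $x\in X$. Now (S4) follows from (T2) with $H=\langle g\rangle$, and (S5) follows from (T3). ∎

## 6. Proof of Theorem A

### The tower

Let $\Gamma_0$ be free pro-$p$ of rank $d$. Let $\Omega_0$ be a point, and choose an epimorphism $\Gamma_0\to L$. This is a model, and $K_0=\Gamma_0$ is ample on $\Omega_0$.

We apply Proposition 5.1 repeatedly, with parameters $N_k,a_k,m_k$ at stage $k$. This produces models $(\Gamma_k,\Omega_k)$ and epimorphisms onto finite $p$-groups
$$\Gamma_k\xrightarrow{\ \psi_k\ }G_k\xleftarrow{\ \pi_k\ }\Gamma_{k+1}.$$
Put $Q_k=\Gamma_k/N_k$ and $K_{k+1}=\ker\pi_k$. After every third surgery we also restrict the new set to one orbit.

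At every stage we require the following.

- $N_k\le K_k$ is admissible, and $m_k\ge2$.
- $K_k$ is $a_k$-ample on $\Omega_k$.
- $\log_p|Q_k:P_i(Q_k)|\ge ki$ for some $i\ge1$.

By (S2) and Lemma 2.5, these conditions hold whenever $N_k$ is small enough and $a_k,m_k$ are large enough. We also take $Q_0$ to be non-trivial and to map onto the prescribed finite $p$-group.

Since $N_{k+1}\le K_{k+1}$, there are epimorphisms $G_{k+1}\to Q_{k+1}\to G_k$. Define
$$G=\varprojlim G_k=\varprojlim Q_k .$$
The remaining choices are made three stages at a time.

**Proposition 6.1.** *The choices can be made so that, for every $k$ divisible by $3$, each subgroup of $\Gamma_{k+3}$ with non-cyclic image in $Q_k$ is $a_{k+3}$-ample on $\Omega_{k+3}$.*

*Proof.* To lighten the notation, write the stage indices $k,\dots,k+3$ as $0,\dots,3$. Let $\mathcal H_i$ be the standard family of subgroups of $\Gamma_i$ with non-cyclic image in $Q_0$. If $H\in\mathcal H_{i+1}$, then $H^\downarrow\in\mathcal H_i$, and these two groups have the same image in $Q_i$.

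**First surgery: ampleness on points.** Take $R_1=1$. By (S5), every member of $\mathcal H_1$ is $1$-ample on every point of $\Omega_1$.

**Second surgery: large rank and long orbits.** Take $R_1=1$ and $m_1=48|\Omega_1|$. Write $\Omega_2=\Omega_1\times\Theta$. Since $Q_1\ne1$, (S4) gives $|\Theta|\ge48$.

By (S3), every $H\in\mathcal H_2$ satisfies
$$H[\{\omega\}\times\Theta]\supseteq K_2[\{\omega\}\times\Theta]\qquad(\omega\in\Omega_1).$$
So $H$ is $a_2$-ample on each block. By (S2) it has rank at least $|\Theta|/2$ on each block, and hence on $\Omega_2$.

Take $j$ from Lemma 2.3, with $\Sigma=\Omega_2$. Let $U$ consist of the $g\in\Gamma_2$ that fix $\Omega_2$ pointwise and satisfy $\chi(g|_\eta)\in p^j\mathbb Z_p$ for all $\eta\in\Omega_2$. This is an open normal subgroup. Define
$$\nu:U\to\mathbb F_p^{\Omega_2},\qquad \nu(g)=\big(p^{-j}\chi(g|_\eta)\bmod p\big)_{\eta\in\Omega_2}.$$
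Then $\nu$ is a $\Gamma_2$-equivariant homomorphism to the permutation module. By the choice of $j$,
$$\dim\nu(H\cap U)\ge|\Theta|/2\qquad\text{for all }H\in\mathcal H_2.\tag{6.1}$$
If $g\in\Gamma_2$ acts non-trivially on $\Omega_1$, then by (S4) it has at most $|\Theta|/48$ orbits on $\Omega_2$. Hence
$$\dim\{v\in\mathbb F_p^{\Omega_2}:vg=v\}\le|\Theta|/48.\tag{6.2}$$

**Third surgery: separation of points.** Take $N_2\le\ker\nu$, and put $\bar U=U/N_2$ and $R_1=\bar U\times C^4$. We regard $\nu$ as defined on $\bar U$, and extend it to $R_1$ by making it trivial on $C^4$. Let $\Omega_3$ be one $\Gamma_3$-orbit in the resulting set $X\times\Xi$.

Let $H\in\mathcal H_3$. Apply (S3) to the blocks $\Sigma=\{\omega\}\times\Theta$ of $\Omega_2$, and then use (S2). This gives two facts.

- $H$ is ample on each point of $\Omega_3$, with a constant independent of $H$.
- $H$ has rank $2$ on any two distinct points lying over the same point of $\Omega_1$.

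Now let $(x_1,\xi_1),(x_2,\xi_2)\in\Omega_3$ lie over different points of $\Omega_1$. Some element of $\Gamma_3$ takes the first point to the second. Let $q\in Q_2$ be its image, and let $q_i$ be the $Q_2$-component of $\bar\xi_i$. Then $q$ acts non-trivially on $\Omega_1$. By (S6) and the equivariance of $\xi\mapsto\bar\xi$, we have $q_2=q_1q$.

Let $H_*$ consist of the elements of $H$ that map into $\bar U$ and fix $x_1$ and $x_2$. Let $\mathcal V=\nu(H_*)$, computed through $\bar U$. By (6.1) and two applications of (S6),
$$\dim\mathcal V\ge|\Theta|/2-8.$$

For $(\alpha,\beta)\in\mathbb F_p^2\setminus\{0\}$, consider the linear map
$$\mathcal V\to\mathbb F_p^{\Omega_2},\qquad v\mapsto\alpha vq_1^{-1}+\beta vq_2^{-1}=(\alpha v+\beta vq^{-1})q_1^{-1}.\tag{6.3}$$
Since $q$ acts unipotently, the kernel consists of vectors fixed by $q$. By (6.2), the map has rank at least
$$|\Theta|/2-8-|\Theta|/48\ \ge\ 4.$$

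Up to scalars there are $p+1$ maps (6.3). A finite $\mathbb F_p$-space is not the union of $p+1$ subspaces of codimension at least $2$, because $p+1<p^2$. So there is $u\in\mathcal V$ with $uq_1^{-1}$ and $uq_2^{-1}$ independent.

Modulo the span of these two vectors, the maps (6.3) still have rank at least $2$. The same argument therefore gives $v\in\mathcal V$ such that
$$uq_1^{-1},\quad uq_2^{-1},\quad vq_1^{-1},\quad vq_2^{-1}$$
are independent.

Choose $g,h\in H_*$ with $\nu(g)=u$ and $\nu(h)=v$. Put $g_i=g|_{x_i}$ and $h_i=h|_{x_i}$. By (S6) these elements of $T$ map into $R_1$, and
$$\nu(\bar\xi_i\bar g_i\bar\xi_i^{-1})=uq_i^{-1},\qquad\nu(\bar\xi_i\bar h_i\bar\xi_i^{-1})=vq_i^{-1}.$$
As $\nu$ factors through $R_1/\Phi(R_1)$, the hypothesis of (T4) holds. So the elements $w_j(g,h)\in H$ fix both points $(x_i,\xi_i)$, and their sections at these points generate $L\times L$. In particular, $H$ has rank $2$ on this pair.

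We have verified the hypotheses of Lemma 2.4 for $\mathcal H_3$. Hence all members of $\mathcal H_3$ are $a_3$-ample on $\Omega_3$ once $a_3$ is large enough. ∎

### The limit group

For $H\le G$, let $H_k\le\Gamma_k$ be the preimage under $\psi_k$ of the image of $H$ in $G_k$. Then $H_k=H_{k+1}^\downarrow$.

**Claim.** *If $H_k$ is $a_k$-ample on $\Omega_k$, then $H\supseteq\ker(G\to G_k)$.*

Indeed, (S3) gives $H_{k+1}\supseteq K_{k+1}$, so $H_{k+1}$ is $a_{k+1}$-ample on $\Omega_{k+1}$. By induction, the image of $H$ in $G_{l+1}$ contains $\ker(G_{l+1}\to G_l)$ for every $l\ge k$. The claim follows because $H$ is closed.

*Generators.* Let $H$ be generated by $d$ elements whose images generate $G_0$. Then $H_0=\Gamma_0$ is $a_0$-ample, and the claim gives $H=G$.

*Subgroups.* If $H$ is not procyclic, then it has non-cyclic image in $Q_k$ for some $k$ divisible by $3$. By Proposition 6.1, $H_{k+3}$ is $a_{k+3}$-ample on $\Omega_{k+3}$. By the claim, $H$ is open.

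*Torsion.* Let $1\ne g\in G$, and choose $k$ such that $g$ is non-trivial in $Q_k$. By (S4), its image in $Q_{k+1}$ acts non-trivially on $\Omega_{k+1}$. Admissibility of $N_{k+1}$ gives $g^{p^2}\ne1$. So $G$ has no element of order $p$ and is torsion-free.

*Growth.* Every $Q_k$ is a quotient of $G$, so $\frac1i\log_p|G:P_i(G)|$ is unbounded. In a pro-$p$ group of rank $r$ this quantity is at most $r$. Thus $G$ has infinite rank, and so it is not $p$-adic analytic [4].

This proves Theorem A. ∎

## 7. Proofs of the corollaries

*Proof of Corollary B.* Open subgroups have dimension $1$. It remains to show that every procyclic subgroup $H$ has dimension $0$.

Let $V_i$ be any one of the following: $G^{p^i}$, the $i$-th iterated $p$-power subgroup, $\Phi_i(G)$, $D_{p^i}(G)$, or $P_{i+1}(G)$. In each case
$$G^{p^i}\le V_i\le P_{i+1}(G).$$
For the dimension subgroups this follows from Lazard's formula $D_n(G)=\prod_{jp^h\ge n}\gamma_j(G)^{p^h}$ (see [4, Chapter 11]). Indeed, $\gamma_j(G)^{p^h}\le P_{j+h}(G)$, and $jp^h\ge p^i$ implies $j+h\ge i+1$. The other cases follow by induction on $i$.

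Consequently
$$\frac{\log_p|HV_i:V_i|}{\log_p|G:V_i|}\le\frac{i}{\log_p|G:P_{i+1}(G)|}.$$
By Theorem A(2), the right-hand side has lower limit $0$. ∎

*Proof of Corollary C.* Open subgroups and procyclic subgroups of $G$ are finitely generated, so $G$ is Noetherian.

Let $N$ be a non-trivial closed normal subgroup of an open subgroup $U$, and suppose that $N$ is not open. Then $N\cong\mathbb Z_p$. For $g\in U$, the group $N\langle g\rangle$ has finite rank, so it is not open and must be procyclic. Hence $N$ has finite index in $N\langle g\rangle$.

Thus $U/N$ is a finitely generated torsion pro-$p$ group. Such groups are finite by Zelmanov's theorem [12]. So $N$ is open, a contradiction. ∎
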